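\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{Definition}{Definition}[subsection]
\newtheorem{Theorem}[Definition]{Theorem}
\newtheorem{Lemma}[Definition]{Lemma}
\newtheorem{Proposition}[Definition]{Proposition}
\newtheorem{Corollary}[Definition]{Corollary}
\newtheorem*{Question*}{Question}
\theoremstyle{remark}
\newtheorem{Example}[Definition]{Example}
\newtheorem{Remark}[Definition]{Remark}

\newcommand{\A}{\mathbf{A}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Qpbar}{\overline{\Q}_p}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calY}{\mathcal{Y}}
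\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\bfl}{\boldsymbol{\lambda}}
\newcommand{\cusp}{\mathrm{cusp}}
\newcommand{\cyc}{\mathrm{cyc}}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}

\title{The Zariski closure of automorphic Galois representations\\ along a cone of weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\footnotesize
\paragraph{Abstract.} We determine the $p$-adic Zariski closure of the Galois representations attached to automorphic forms of fixed level on a definite unitary group, when the weight is confined to a cone such as a single ray. After a set of density zero is discarded, the closure is a union of irreducible components of a locus of partially de Rham representations, and its dimension is the exponent of growth of the number of forms. The prime $p$ is arbitrary and there is no condition on slopes. In place of the infinite fern, the proof compares the $p$-adic and the complex size of a determinant of Hecke eigenvalues.
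}

\tableofcontents

\section{Introduction}

\subsection{Background}

Automorphic forms give a countable set of points in the $p$-adic deformation spaces of Galois representations. The study of the Zariski closure of this set goes back to F. Gouv\^ea and B. Mazur (\cite{GM98}). They observed that two Coleman families pass through a typical eigenform of level prime to $p$. The resulting \emph{infinite fern} forces the closure of the modular points to be at least two-dimensional, and twisting supplies a third dimension. For recent work in rank two, see \cite{Zha25, Ope26}.

G. Chenevier formulated the density problem for conjugate self-dual representations of a CM field and treated the unobstructed case in rank three (\cite{Che11}; see also \cite{All19}). In arbitrary rank, Hellmann--Margerin--Schraen proved under Taylor--Wiles hypotheses that the closure of the automorphic points is a union of irreducible components of the deformation space (\cite{HMS22}). Hernandez--Schraen obtained such a result for the closure of the infinite fern without those hypotheses, when the places above $p$ are unramified and split (\cite{HS22}).

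These theorems use two kinds of freedom: the weight moves in every direction, and the forms have many refinements of finite slope. Natural families often lack the first. Examples are the forms of parallel weight, the forms of scalar weight, and the forms whose weight varies at only one embedding. Parabolic eigenvarieties (\cite{BSW21, BD24}) interpolate some of these families, but their dimension is at most that of the weight space. The second freedom is lost for forms that are supercuspidal at $p$. For these, Emerton--Pa\v{s}k\=unas proved a density theorem by letting the level at $p$ grow (\cite{EP20}). This leaves the following form of the density problem, which to our knowledge has not been answered.

\begin{Question*}
Fix the level and confine the weight to a cone, for instance to a ray. What is the Zariski closure of the corresponding Galois representations, and what is its dimension?
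\end{Question*}

We answer this question for definite unitary groups, up to a set of forms of density zero. As in the theorems above, the answer is a union of irreducible components of a space defined purely in Galois-theoretic terms.

\subsection{Automorphic points along a cone of weights}\label{ss:introcone}

Let $F$ be a CM field with maximal totally real subfield $F^+$ and complex conjugation $c$, and let $n\geq 2$. Let $G$ be a unitary group in $n$ variables for $F/F^+$, with centre $Z_G$, and let $U=\prod_v U_v\subset G(\A_{F^+}^\infty)$ be a compact open subgroup. We work throughout under the following customary assumptions:
\begin{itemize}
\item $F/F^+$ is unramified at every finite place;
\item $G$ is compact at the infinite places and quasi-split at the finite places;
\item $U_v$ is hyperspecial when $v$ is inert in $F$, and $U\cap Z_G(F^+)=\{1\}$.
\end{itemize}
Let $p$ be any prime. It may be $2$, it may ramify in $F^+$, and the places above it may be split or inert in $F$. Fix a finite $c$-stable set $S$ of finite places of $F$ containing those above $p$ and those at which $U$ is not hyperspecial. Let $\calX$ be Chenevier's rigid analytic space (\cite{Che14}) whose $\Qpbar$-points are the continuous semisimple representations
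\[
\rho:\Gal_{F,S}\rightarrow \GL_n(\Qpbar)\quad\text{ with }\quad \rho^c\cong\rho^\vee\otimes\chi_{\cyc}^{1-n}.
\]

Choose a CM type $\Phi$. A dominant weight is an element $\mu=(\mu_{\tau,i})\in(\Z^n)^\Phi$ with $\mu_{\tau,1}\geq\dots\geq\mu_{\tau,n}$ for all $\tau$. The eigenforms of level $U$ and weight $\mu$ define a finite set $\calA_\mu\subset\calX(\Qpbar)$. Its points have Hodge--Tate weights $k(\mu)_{\tau,i}=\mu_{\tau,i}+n-i$.

Fix a dominant weight $\mu_0$ and linearly independent dominant weights $\nu_1,\dots,\nu_r$. Consider the cone
\[
\calC=\{\mu_0+a_1\nu_1+\dots+a_r\nu_r : a_1,\dots,a_r\in\Z_{\geq0}\},
\]
and let $\calC(X)$ be the part where all $a_l\leq X$. Put $\calA=\bigsqcup_{\mu\in\calC}\calA_\mu$. For $\calS\subset\calA$, we write $\calS(X)$ for the set of points of $\calS$ with weight in $\calC(X)$. Densities refer to the ratio $\#\calS(X)/\#\calA(X)$ as $X\rightarrow\infty$.

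The cone determines a Levi subgroup. Write $i\sim_\tau j$ if $(\nu_l)_{\tau,i}=(\nu_l)_{\tau,j}$ for all $l$; this says that the gap $k(\mu)_{\tau,i}-k(\mu)_{\tau,j}$ is constant on $\calC$. Set
\begin{align*}
N&=\#\{(\tau,i,j): \tau\in\Phi,\ i<j,\ i\not\sim_\tau j\}, & \delta&=r+N,\\
h&=\max\{k(\mu_0)_{\tau,i}-k(\mu_0)_{\tau,j}: \tau\in\Phi,\ i\sim_\tau j\}, & m_\tau&=\#\{(i,j): i\sim_\tau j\}.
\end{align*}
We always assume $N\geq1$, which only excludes cones along which the weight changes by powers of the determinant. Let $L$ be the affine subspace of $(\mathbb{A}^n)^\Phi$ through $k(\mu_0)$ with directions $\nu_1,\dots,\nu_r$.

\begin{Definition}\label{def:CdR}
An $n$-dimensional $p$-adic representation $\rho$ of $\Gal_{F,S}$ is \textbf{$\calC$-de Rham} if the following hold.
\begin{enumerate}
\item[(dR1)] Its Hodge--Tate--Sen weights at the embeddings $\tau\in\Phi$ can be ordered so as to give a point of $L$.
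\item[(dR2)] For every $\tau\in\Phi$, inducing the place $w\mid p$,
\[
\dim\left(\End(\rho)\otimes_{\tau,F_w}t^{-h}B_{\dR}^+/t^{h+1}B_{\dR}^+\right)^{\Gal_{F_w}}\geq m_\tau .
\]
\end{enumerate}
We denote by $\calY\subset\calX$ the set of points that are $\calC$-de Rham or reducible.
\end{Definition}

Condition (dR2) retains the part of the de Rham property that involves the constant gaps. The set $\calY$ is a closed analytic subset containing $\calA$ (Proposition \ref{prop:closed}), and we give it the reduced structure. Reducible points are included only for convenience in proving closedness. Our main result is the following.

\begin{Theorem}[Theorem \ref{thm:main} and Corollary \ref{cor:types}]\label{thm:intromain}
There is a subset $\calA'\subset\calA$ of density one, consisting of irreducible representations, with the following properties.
\begin{itemize}
\item The Zariski closure of $\calA'$ in $\calX$ is a finite union of irreducible components of $\calY$, each of dimension $\delta=r+N$.
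\item The space $\calY$ is smooth at every point of $\calA'$.
\item The closure of any subset of $\calA$ of positive upper density contains one of these components. This applies in particular to forms of a prescribed supercuspidal type at $p$, as in Corollary \ref{cor:types}.
\end{itemize}
\end{Theorem}

We shall see that $\#\calA(X)\asymp X^\delta$. The dimension of the closure is therefore the exponent of growth of the family, and it does not depend on $p$.

\begin{Example}
\begin{enumerate}
\item[(i)] Let $r=1$ and suppose that $(\nu_1)_\tau=(1,\dots,1,0,\dots,0)$, with $a$ ones and $0<a<n$, for every $\tau$. Then $\delta=a(n-a)[F^+:\Q]+1$. For $n=2$ this is the case of parallel weight.
\item[(ii)] Let $r=1$, and let $\nu_1$ be $(1,0,\dots,0)$ at one embedding and zero at the others. Then $\delta=n$, however $p$ decomposes in $F$.
\item[(iii)] If $r=n[F^+:\Q]$, then $\calY=\calX$ and $\delta=\frac{n(n+1)}{2}[F^+:\Q]$. This is the dimension found in \cite{HMS22, HS22}.
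\end{enumerate}
\end{Example}

\subsection{Automorphic points on analytic subsets}

The upper bound for the dimension comes from a tangent space computation and Thorne's theorem on adjoint Selmer groups (\cite{Tho22}). The difficulty is the lower bound, since we have no family through the points of $\calA$ to begin with. We obtain it by showing that an analytic subset of small dimension cannot hold many automorphic points.

Let $\calA^{\cusp}\subset\calA$ be the set of points whose base change to $\GL_n$ is cuspidal. It carries an action of $\Aut(\C/\widetilde F)$, where $\widetilde F\subset\C$ is the Galois closure of $F$.

\begin{Theorem}[Theorem \ref{thm:count}]\label{thm:introcount}
Let $\calZ\subset\calX$ be a closed analytic subset of dimension at most $d$, where $d\geq1$. For $X\geq2$ and any $\Aut(\C/\widetilde F)$-stable subset $\calS\subset\calA^{\cusp}(X)$, we have
\[
\#(\calS\cap\calZ)^{1+1/d}\ll_{\calZ,d}\#\calS\cdot X\log X .
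\]
\end{Theorem}

To prove this, we form a determinant whose rows are indexed by eigenforms and whose columns are indexed by Hecke operators. Rankin--Selberg theory lets us choose the operators so that the determinant is non-zero and not too large. Its square is an integer, and the rows lying on $\calZ$ make it divisible by a high power of $p$.

This is the determinant method of Bombieri--Pila (\cite{BP89}), in the $p$-adic form due to Heath-Brown (\cite{HB02}), with the weight in the role of the logarithmic height. The almost orthogonality of Hecke eigenvalues that we use is the one behind the large sieve of Duke--Kowalski (\cite{DK00}). Congruences between eigenforms were used by Calegari--Emerton to produce powers of $p$ in the index of a Hecke algebra (\cite{CE04}).

\begin{Remark}
Two questions are left open.
\begin{enumerate}
\item[(i)] We do not determine which components of $\calY$ occur. For a cone of full rank, this is the remaining part of Chenevier's conjecture.
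\item[(ii)] We do not describe the closure of the set $\calA\smallsetminus\calA'$ of density zero.
\end{enumerate}
\end{Remark}

\subsection{Organisation of the paper}

\paragraph{Part I: Counting (Sect. \ref{s:aut} and Sect. \ref{s:det}).} In Sect. \ref{s:aut}, we count the points of $\calA$, show that almost all of them are irreducible over the cyclotomic tower, and place them in a bounded part of $\calX$. Theorem \ref{thm:introcount} is proved in Sect. \ref{s:det}.

\paragraph{Part II: Geometry (Sect. \ref{s:dR} and Sect. \ref{s:closure}).} In Sect. \ref{s:dR}, we show that $\calY$ is closed and bound its tangent spaces. The two parts are combined in Sect. \ref{s:closure}.

\subsection*{Conventions}

\begin{itemize}
\item We fix an isomorphism $\Qpbar\cong\C$ and use it to identify complex and $p$-adic embeddings of $F$. The valuation $v_p$ satisfies $v_p(p)=1$.
\item Rigid spaces are taken over a finite extension $E$ of $\Q_p$ containing $\widetilde F$, with ring of integers $\calO$ and uniformiser $\varpi$. We enlarge $E$ when necessary.
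\item For a finite place $w$ of $F$, we write $q_w$ for the size of the residue field and $\Frob_w$ for a geometric Frobenius. The cyclotomic character $\chi_{\cyc}$ has Hodge--Tate weight $-1$.
\item RACSDC stands for regular algebraic, conjugate self-dual and cuspidal.
\item Implied constants may depend on $F$, $G$, $U$, $S$, $p$ and $\calC$. They never depend on $X$ or on an individual weight.
\end{itemize}

\section{Automorphic points for definite unitary groups}\label{s:aut}

This section collects what we need about the set $\calA$. We recall the automorphic input in Sect. \ref{ss:input}, count the points in Sect. \ref{ss:number}, and locate them in $\calX$ in Sect. \ref{ss:bounded}.

\subsection{Algebraic modular forms and Galois representations}\label{ss:input}

Let $V_\mu$ be the irreducible representation of $G(F^+\otimes_\Q\C)=\prod_{\tau\in\Phi}\GL_n(\C)$ of highest weight $\mu$, and put
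\[
S_\mu=\{f:G(\A_{F^+}^\infty)/U\rightarrow V_\mu\ :\ f(\gamma g)=\gamma f(g)\text{ for all }\gamma\in G(F^+)\}.
\]
This is the sum, with multiplicities, of the spaces $(\pi^\infty)^U$ for the automorphic representations $\pi$ of $G$ with $\pi_\infty\cong V_\mu^\vee$. At a split place $v=ww^c$, we identify $G(F_v^+)$ with $\GL_n(F_w)$. Let $\calH$ be the polynomial ring over $\Z$ in the usual Hecke operators $T_w^{(i)}$, for $1\leq i\leq n$ and $w\notin S$ split over $F^+$. It acts semisimply on $S_\mu$.

\begin{Theorem}\label{thm:input}
Let $\pi$ contribute to $S_\mu$.
\begin{enumerate}
\item[(i)] There is an isobaric base change $\Pi$ of $\pi$ to $\GL_n(\A_F)$. It agrees with $\pi$ at the split places and is unramified at the inert ones. If $\Pi$ is cuspidal, then it is RACSDC of weight $\mu$, the multiplicity of $\pi$ is one, and no other representation contributing to $S_\mu$ has base change $\Pi$.
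\item[(ii)] There is a point $\rho\in\calX(\Qpbar)$ which is de Rham above $p$, with Hodge--Tate weights $k(\mu)$ at $\Phi$. At every finite place $w$, its Weil--Deligne representation agrees up to semisimplification with the parameter of $\Pi_w\otimes|\det|^{(1-n)/2}$. If $\rho$ is irreducible, then $\Pi$ is cuspidal.
\end{enumerate}
Now let $\Pi$ be any RACSDC representation of $\GL_n(\A_F)$.
\begin{enumerate}
\item[(iii)] It is tempered at every finite place. For every prime $\ell$ and every isomorphism $\overline{\Q}_\ell\cong\C$, it has an $\ell$-adic representation with the local properties in (ii). The Weil--Deligne representations are pure, and the representation is crystalline at $w\mid\ell$ when $\Pi_w$ is unramified.
\item[(iv)] Let $\alpha_{w,1},\dots,\alpha_{w,n}$ be the Satake parameters at an unramified place $w$. The numbers $\beta_{w,i}=q_w^{(n-1)/2}\alpha_{w,i}$ are algebraic. For $\sigma\in\Aut(\C)$, there is a RACSDC representation $\Pi^\sigma$ of the same conductor for which these numbers are the $\sigma(\beta_{w,i})$. Its weight is obtained from that of $\Pi$ by permuting the embeddings of $F$.
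\end{enumerate}
\end{Theorem}
\begin{proof}
Part (i) is \cite[Corollaire 5.3, Th\'eor\`emes 5.4 and 5.9]{Lab11}. For (iii), see \cite[Theorem 2.1.1]{BLGGT14} and \cite{Car12, Car14}. Part (ii) follows from the cuspidal case, applied to suitable twists of the constituents of $\Pi$, as in \cite[Sect. 2]{Gue11}. Part (iv) is \cite[Th\'eor\`eme 3.13]{Clo90}.
\end{proof}

The places of $F$ that are split over $F^+$ have density one. Hence $\calA_\mu$ is in bijection with the set of eigensystems of $\calH$ in $S_\mu$. A point $x\in\calA_\mu$ determines its Galois representation $\rho_x$ and, by strong multiplicity one, its base change $\Pi_x$.

\begin{Lemma}\label{lem:mult}
\begin{enumerate}
\item[(i)] If $\Pi_x$ is cuspidal, the $x$-eigenspace of $S_\mu$ has dimension $O(1)$.
\item[(ii)] The group $\Aut(\C/\widetilde F)$ permutes $\calA^{\cusp}\cap\calA_\mu$, with $\Pi_{\sigma x}=\Pi_x^\sigma$.
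\end{enumerate}
\end{Lemma}
\begin{proof}
By Theorem \ref{thm:input} (i), the eigenspace is $(\pi^\infty)^U$ for a single $\pi$. Its dimension is bounded in terms of $U$ by uniform admissibility (\cite{Ber74}). For (ii), note that $V_\mu$ is defined over $\widetilde F$, so that $S_\mu$ has an $\calH$-stable $\widetilde F$-structure.
\end{proof}

\subsection{The number of automorphic points}\label{ss:number}

We use the elementary trace formula for a group that is compact at infinity, as in \cite{CC09}. Haar measure on $G(\A_{F^+}^\infty)$ is normalised so that $U$ has volume $1$.

\begin{Lemma}\label{lem:trace}
There is a constant $m>0$ with the following property. Let $\phi$ be a compactly supported $U$-bi-invariant function whose support contains no non-trivial element of $Z_G(F^+)$. Then
\[
\tr(\phi\,|\,S_\mu)=(m\phi(1)+o(1))\dim V_\mu\quad\text{ as }\dim V_\mu\rightarrow\infty .
\]
In particular, $\dim S_\mu\sim m\dim V_\mu$.
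\end{Lemma}
\begin{proof}
Let $g_i$ be representatives of the finite set $G(F^+)\backslash G(\A_{F^+}^\infty)/U$, and put $\Gamma_i=G(F^+)\cap g_iUg_i^{-1}$. We have the finite sum
\[
\tr(\phi\,|\,S_\mu)=\sum_i\frac{1}{\#\Gamma_i}\sum_{\gamma\in G(F^+)}\phi(g_i^{-1}\gamma g_i)\tr(\gamma\,|\,V_\mu).
\]
The terms with $\gamma=1$ give the main term, with $m=\sum_i1/\#\Gamma_i$.

Any other $\gamma$ that contributes is non-central at every $\tau\in\Phi$. For a non-central $g\in\mathrm{SU}(n)$, some convolution power of the invariant probability measure on the conjugacy class of $g$ is absolutely continuous (\cite{Rag72}). By the Riemann--Lebesgue lemma, $\chi(g)/\chi(1)\rightarrow0$ as the degree of the irreducible character $\chi$ tends to infinity. Now $|\tr(\gamma\,|\,V_\mu)|/\dim V_\mu$ is a product over $\Phi$ of the absolute values of such ratios. Each factor is at most $1$, and the factor of largest degree tends to $0$.
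\end{proof}

\begin{Definition}
A point $x\in\calA_\mu$ is \textbf{good} if $\rho_x$ remains irreducible on $\Gal_{F(\zeta_{p^\infty})}$.
\end{Definition}

Good points have cuspidal base change. We show that almost every point is good by an equidistribution argument in the style of Serre (\cite{Ser97}).

\begin{Proposition}\label{prop:good}
As $\dim V_\mu\rightarrow\infty$, the sum of the eigenspaces in $S_\mu$ of the points that are not good has dimension $o(\dim V_\mu)$.
\end{Proposition}
\begin{proof}
Let $F'$ be the maximal subextension of $F(\zeta_{p^\infty})/F$ of exponent dividing $n$. It is finite over $F$. Fix a place $w\notin S$ of $F$ which is split over $F^+$ and splits completely in $F'$.

\noindent\textbf{Step 1.} If $x$ is not good, then $\rho_x|_{\Gal_{F'}}$ is reducible.

We may assume that $\rho_x$ is irreducible. The commutant of $\rho_x(\Gal_{F(\zeta_{p^\infty})})$ has dimension greater than $1$. It is a semisimple representation of the abelian group $\Gal(F(\zeta_{p^\infty})/F)$, in which the trivial character occurs once. Thus $\rho_x\cong\rho_x\otimes\chi$ for a non-trivial character $\chi$ of this group. Taking determinants gives $\chi^n=1$. So $\chi$ is trivial on $\Gal_{F'}$, and $\rho_x|_{\Gal_{F'}}$ has a non-scalar endomorphism.

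\noindent\textbf{Step 2.} For $\emptyset\neq I\subsetneq\{1,\dots,n\}$, put
\[
g_I(\alpha)=\Big(\prod_{i\in I}\alpha_i\Big)^n\Big(\prod_{i=1}^n\alpha_i\Big)^{-\#I}.
\]
There is a set $\Xi_\mu\subset\C$ of size $O(1)$ such that, if $x\in\calA_\mu$ is not good, the Satake parameter $\alpha$ of $\Pi_x$ at $w$ satisfies $g_I(\alpha)\in\Xi_\mu$ for some $I$.

Let $\rho'$ be a non-zero proper subrepresentation of $\rho_x|_{\Gal_{F'}}$. For a suitable $I$, we have
\[
g_I(\alpha)=\det\rho'(\Frob_w)^n\det\rho_x(\Frob_w)^{-\#I}.
\]
It therefore suffices to show that, for given $\mu$, there are $O(1)$ possibilities for the de Rham characters $\det\rho'$ and $\det\rho_x$. There are $O(1)$ possibilities for their Hodge--Tate weights. Only finitely many Bernstein components have vectors fixed by a given compact open subgroup (\cite{Ber84}). So, by Theorem \ref{thm:input} (i) and (ii), the Weil--Deligne representations of these characters are trivial on open subgroups of inertia that do not depend on $x$ or $\mu$. Two such characters with the same Hodge--Tate weights differ by a finite order character of bounded conductor. There are finitely many of those by class field theory.

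\noindent\textbf{Step 3.} Conclusion.

Let $\Omega$ be the set of Satake parameters of unitary unramified representations of $\GL_n(F_w)$, taken up to permutation and scaling. It is compact. Let $\omega_\mu$ be the probability measure on $\Omega$ defined by a basis of eigenforms of $S_\mu$.

Consider the spherical Hecke operators at $w$ that are supported on elements of unit determinant. Their Satake transforms are the symmetric Laurent polynomials of degree zero. On $\Omega$, these separate points and are stable under complex conjugation, so they are dense in the continuous functions. A central element of $G(F^+)$ in the support of such an operator lies in $U$, and hence is trivial. By Lemma \ref{lem:trace}, $\omega_\mu$ converges weakly to the image $\omega$ of the Plancherel measure. The latter is absolutely continuous on the compact torus (\cite{Mac71}).

For $z\in\C$ and $\eta\geq0$, let $\Omega(z,\eta)$ be the closed set on which $|g_I-z|\leq\eta$ for some $I$. Each $g_I$ is a non-trivial character, so $\omega(\Omega(z,0))=0$. Suppose the proposition fails. By Step 2, there are $\theta>0$, weights $\mu_j$ with $\dim V_{\mu_j}\rightarrow\infty$, and numbers $z_j$ with $\omega_{\mu_j}(\Omega(z_j,0))\geq\theta$. The $z_j$ are bounded, so we may assume $z_j\rightarrow z$. Weak convergence gives $\omega(\Omega(z,\eta))\geq\theta$ for every $\eta>0$. Letting $\eta\rightarrow0$ gives a contradiction.
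\end{proof}

\begin{Corollary}\label{cor:number}
We have $\#\calA(X)\asymp X^\delta$ for large $X$, and the good points have density one.
\end{Corollary}
\begin{proof}
By Weyl's formula, $\dim V_\mu\ll X^N$ on $\calC(X)$, and $\dim V_\mu\gg X^N$ when all $a_l$ lie in $[X/2,X]$. Hence $\sum_{\mu\in\calC(X)}\dim V_\mu\asymp X^\delta$. Since $\#\calA_\mu\leq\dim S_\mu\ll\dim V_\mu$, we get the upper bound. When $\dim V_\mu$ is large, $\calA_\mu$ has $\gg\dim V_\mu$ good points and $o(\dim V_\mu)$ other points, by Lemma \ref{lem:mult} (i), Lemma \ref{lem:trace} and Proposition \ref{prop:good}. The weights for which $\dim V_\mu$ is below a fixed bound contribute $O(X^r)$ points, and $r<\delta$.
\end{proof}

\subsection{Boundedness}\label{ss:bounded}

The space $\calX$ is a disjoint union of subspaces $\calX_{\overline D}$ indexed by residual determinants. Each is the generic fibre of a complete noetherian local ring $R_{\overline D}$, which is topologically generated by the coefficients of the universal characteristic polynomials (\cite[Sect. 3]{Che14}). The next proof uses the classical device of trading weight for level modulo $p$ (cf. \cite{AS86}).

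\begin{Proposition}\label{prop:bounded}
The set $\calA$ meets only finitely many $\calX_{\overline D}$. For each of these, there are a surjection $\calO[\![z_1,\dots,z_s]\!]\rightarrow R_{\overline D}$ and a number $\eta>0$ such that $v_p(z_i(x))\geq\eta$ for all $i$ and all $x\in\calA\cap\calX_{\overline D}$.
\end{Proposition}
\begin{proof}
Via $f\mapsto(g\mapsto g_p^{-1}f(g))$, regard $S_\mu$ as the space of functions $f:G(F^+)\backslash G(\A_{F^+}^\infty)\rightarrow V_\mu$ with $f(gu)=u_p^{-1}f(g)$ for $u\in U$. After a conjugation, $U_p$ maps into $\prod_\Phi\GL_n(\overline{\Z}_p)$. Let $U'\subset U$ be the preimage of the principal congruence subgroup of level $p$. An integral model of $V_\mu$ gives a $U_p$-stable lattice $V_\mu^\circ$ such that $U'$ acts trivially on $V_\mu^\circ/p$. The group $U'$ does not depend on $\mu$.

Let $J\subset\calH$ be the annihilator of the $\mathbf{F}_p$-valued functions on the finite set $G(F^+)\backslash G(\A_{F^+}^\infty)/U'$. Then $\calH/J$ is a finite $\mathbf{F}_p$-algebra. Scale an eigenform $f$ for $x$ so that it takes values in $V_\mu^\circ$ and is non-zero modulo the maximal ideal. Since $J$ kills $f$ modulo $p$, the eigenvalue of every element of $J$ lies in $p\overline{\Z}_p$. In particular, only finitely many residual eigensystems occur. We take $E$ large enough for all of them.

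By the Chebotarev density theorem, $\calH\otimes\calO\rightarrow R_{\overline D}$ has dense image. We can therefore choose $z_1,\dots,z_s\in\calH\otimes\calO$ whose images, together with $\varpi$, generate the maximal ideal. As $(\calH/J)\otimes\calO$ is finite, there are $a,b\geq1$ with $z_i^a(z_i^b-1)\in J\otimes\calO$ for all $i$. At a point $x\in\calA\cap\calX_{\overline D}$, the second factor is a unit. Hence $v_p(z_i(x))\geq1/a$.
\end{proof}

\section{A determinant of Hecke eigenvalues}\label{s:det}

Here we prove Theorem \ref{thm:introcount}. The $p$-adic estimate is given in Sect. \ref{ss:padic} and the complex estimate in Sect. \ref{ss:complex}. We compare them in Sect. \ref{ss:compare}.

\subsection{The \texorpdfstring{$p$}{p}-adic estimate}\label{ss:padic}

\begin{Lemma}\label{lem:padic}
Let $\calZ$ be a closed analytic subset of the open unit polydisc with coordinates $z_1,\dots,z_s$. Suppose $\dim\calZ\leq d$, where $d\geq1$, and let $\eta>0$. There are constants $c_0>0$ and $P_0$ with the following property. Let $P\geq P_0$, let $x_1,\dots,x_P\in\calZ(\Qpbar)$ be points all of whose coordinates have valuation at least $\eta$, and let $f_1,\dots,f_P\in\calO[\![z_1,\dots,z_s]\!]$. Then
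\[
v_p\big(\det(f_j(x_i))_{i,j}\big)\geq c_0P^{1+1/d}.
\]
\end{Lemma}
\begin{proof}
Enlarge $E$ so that $2v_p(\varpi)\leq\eta$, and put $y_l=z_l/\varpi$. Let $I\subset E\langle y\rangle$ be the ideal of the part of $\calZ$ where all $|y_l|\leq1$, and put $A=\calO\langle y\rangle/(I\cap\calO\langle y\rangle)$. This ring is flat over $\calO$, so $\dim A/\varpi=\dim A[1/p]\leq d$. Each $f_j$ defines an element of $A$.

We may assume that $\mathfrak{m}=(\varpi,y_1,\dots,y_s)$ is a proper ideal of $A$, since otherwise there are no points $x_i$. Let $\widehat A$ be the $\mathfrak{m}$-adic completion. Evaluation at $x_i$ extends to $\widehat A$ and sends $\mathfrak{m}$ to elements of valuation at least $v_p(\varpi)$. Choose $u_1,\dots,u_d\in\mathfrak{m}\widehat A$ such that $\widehat A/(\varpi,u_1,\dots,u_d)$ is artinian. Then $\widehat A$ is generated over $\calO[\![u_1,\dots,u_d]\!]$ by finitely many elements $b_1,\dots,b_g$. Thus every $f_j$ is a convergent $\calO$-linear combination of the elements $b_lu^e$, for $1\leq l\leq g$ and $e\in\Z_{\geq0}^d$.

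Expand the determinant multilinearly in its columns. We obtain a convergent $\calO$-linear combination of determinants whose columns are the values of $b_{l_j}u^{e_j}$, for $P$ distinct pairs $(l_j,e_j)$. Each of these has valuation at least $v_p(\varpi)\sum_j|e_j|$. Put $T=\lfloor(P/2g)^{1/d}\rfloor$. At most $gT^d\leq P/2$ pairs $(l,e)$ satisfy $|e|<T$. Therefore $\sum_j|e_j|\geq PT/2$, and the lemma follows.
\end{proof}

\subsection{The complex estimate}\label{ss:complex}

Let $\bfl=(\lambda_w)_{w\notin S}$ run over the collections of partitions with at most $n$ parts, indexed by the finite places of $F$ outside $S$, and almost all empty. Put $\|\bfl\|=\prod_wq_w^{|\lambda_w|}$. For a RACSDC representation $\Pi$ unramified outside $S$, define
\[
a_\Pi(\bfl)=\prod_{w\notin S}s_{\lambda_w}(\alpha_{w,1},\dots,\alpha_{w,n}),
\]
where $s_\lambda$ is the Schur polynomial. Temperedness and the bound $s_\lambda(1,\dots,1)\leq n^{|\lambda|}$ give
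\begin{equation}\label{eq:trivialbound}
|a_\Pi(\bfl)|\leq\|\bfl\|^n .
\end{equation}

Let $\widetilde\calA(X)$ be the set of all $\Pi_x^\sigma$ with $x\in\calA^{\cusp}(X)$ and $\sigma\in\Aut(\C)$. By Lemma \ref{lem:mult} (ii) and Corollary \ref{cor:number}, it has $O(X^\delta)$ elements. They have bounded conductor and weights of size $O(X)$.

\begin{Proposition}\label{prop:indep}
There is a constant $B$ such that, for all large $X$, the vectors $(a_\Pi(\bfl))_{\|\bfl\|\leq2X^B}$, for $\Pi\in\widetilde\calA(X)$, are linearly independent.
\end{Proposition}
\begin{proof}
Let $\Pi,\Pi'\in\widetilde\calA(X)$. Cauchy's identity gives, for $\operatorname{Re}s>1$,
\[
L^S(s,\Pi\times\Pi'^\vee)=\sum_{\bfl}a_\Pi(\bfl)\overline{a_{\Pi'}(\bfl)}\,\|\bfl\|^{-s}.
\]
By conjugate self-duality, the central characters are trivial on the diagonal copy of $\R_{>0}$. So this function is entire if $\Pi\neq\Pi'$. If $\Pi=\Pi'$, its only pole in $\operatorname{Re}s\geq1/2$ is a simple pole at $s=1$.

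The analytic conductors are bounded by a fixed power of $X$. The preconvex bound (\cite[Sect. 1]{Bru06}) and Brumley's lower bound for the residue (\cite[Theorem 3]{Bru06}) therefore give a constant $A$ such that
\[
L^S(\tfrac12+iy,\Pi\times\Pi'^\vee)\ll\big(X(1+|y|)\big)^A\quad\text{ and }\quad\operatorname{Res}_{s=1}L^S(s,\Pi\times\Pi^\vee)\gg X^{-A}.
\]
Omitting the Euler factors at $S$ is harmless here: by temperedness, they are bounded above and below on $\operatorname{Re}s\geq1/2$.

Fix a non-zero smooth function $\psi\geq0$ supported in $[1,2]$, with Mellin transform $\widehat\psi$. For $T\geq1$, consider the Gram matrix
\[
\mathbf{G}_{\Pi,\Pi'}=\sum_{\bfl}a_\Pi(\bfl)\overline{a_{\Pi'}(\bfl)}\,\psi(\|\bfl\|/T)=\frac{1}{2\pi i}\int_{\operatorname{Re}s=2}L^S(s,\Pi\times\Pi'^\vee)\widehat\psi(s)T^s\,ds .
\]
Move the contour to $\operatorname{Re}s=1/2$. The off-diagonal entries are $O(X^AT^{1/2})$. Each diagonal entry is a main term $\gg X^{-A}T$ plus $O(X^AT^{1/2})$. The matrix has size $O(X^\delta)$. Take $T=X^B$ with $B=4A+2\delta+2$. For large $X$, the matrix $\mathbf{G}$ is then strictly diagonally dominant, hence invertible.
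\end{proof}

\subsection{Comparison of the estimates}\label{ss:compare}

\begin{Theorem}\label{thm:count}
Let $\calZ\subset\calX$ be a closed analytic subset of dimension at most $d$, where $d\geq1$. For $X\geq2$ and any $\Aut(\C/\widetilde F)$-stable subset $\calS\subset\calA^{\cusp}(X)$, we have
\[
\#(\calS\cap\calZ)^{1+1/d}\ll_{\calZ,d}\#\calS\cdot X\log X .
\]
\end{Theorem}
\begin{proof}
We may assume that $X$ is large and that $\calS\neq\emptyset$. By Proposition \ref{prop:bounded}, we may also assume that $\calZ$ lies in a single $\calX_{\overline D}$. Let $\Pi_1,\dots,\Pi_Q$ be the distinct $\Aut(\C)$-conjugates of the $\Pi_x$ with $x\in\calS$. Then $Q\leq[\widetilde F:\Q]\cdot\#\calS$. Choose a positive integer $\kappa\ll X$ such that all their Hodge--Tate weights, at all embeddings, are at least $-\kappa$. For $\Pi$ among them, put
\[
b_\Pi(\bfl)=\|\bfl\|^{\kappa+(n-1)/2}a_\Pi(\bfl)=\prod_{w\notin S}s_{\lambda_w}(q_w^\kappa\beta_{w,1},\dots,q_w^\kappa\beta_{w,n}).
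\]

\noindent\textbf{Step 1.} The numbers $b_\Pi(\bfl)$ are algebraic integers, and $b_{\Pi^\sigma}(\bfl)=\sigma(b_\Pi(\bfl))$.

The second assertion is Theorem \ref{thm:input} (iv). For the first, fix a prime $\ell$ and an isomorphism $\overline{\Q}_\ell\cong\C$. If $w\nmid\ell$, then $\beta_{w,i}$ is an eigenvalue of $\Frob_w$ in an $\ell$-adic representation, hence a unit. If $w\mid\ell$, it is an eigenvalue of the linearised Frobenius of a crystalline representation with Hodge--Tate weights at least $-\kappa$. Weak admissibility shows that $q_w^\kappa\beta_{w,i}$ is integral.

\noindent\textbf{Step 2.} Construction of the determinant.

By Proposition \ref{prop:indep}, there are $\bfl_1,\dots,\bfl_Q$ with $\|\bfl_j\|\leq2X^B$ such that
\[
\Delta=\det\big(b_{\Pi_i}(\bfl_j)\big)_{1\leq i,j\leq Q}\neq0 .
\]
The group $\Aut(\C)$ permutes the rows, so $\Delta^2$ is a non-zero rational integer. By \eqref{eq:trivialbound}, we have $|\Delta|\leq Q!\,(2X^B)^{(\kappa+2n)Q}$. Since $Q\ll X^\delta$, it follows that
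\begin{equation}\label{eq:upper}
v_p(\Delta)\leq\frac{\log|\Delta|}{\log p}\ll QX\log X .
\end{equation}

\noindent\textbf{Step 3.} Divisibility by $p$.

A Schur polynomial is an integral polynomial in the elementary symmetric functions. Hence, for each $j$, there is $f_j\in R_{\overline D}$ with $f_j(x)=b_{\Pi_x}(\bfl_j)$ for all $x\in\calS\cap\calX_{\overline D}$. Embed $\calX_{\overline D}$ in a polydisc by Proposition \ref{prop:bounded}, and put $P=\#(\calS\cap\calZ)$. We may assume $P\geq P_0$, with $P_0$ as in Lemma \ref{lem:padic}.

Take the Laplace expansion of $\Delta$ along the $P$ rows indexed by $\calS\cap\calZ$. By Lemma \ref{lem:padic}, every $P\times P$ minor in these rows has valuation at least $c_0P^{1+1/d}$. The complementary minors are integral by Step 1. Thus $v_p(\Delta)\geq c_0P^{1+1/d}$, and the theorem follows from \eqref{eq:upper}.
\end{proof}

\begin{Corollary}\label{cor:saving}
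If $\calZ\subset\calX$ is a closed analytic subset of dimension less than $\delta$, then
\[
\#(\calA^{\cusp}(X)\cap\calZ)\ll_\calZ X^{\delta-1/\delta}\log X .
\]
\end{Corollary}
\begin{proof}
Since $N\geq1$, we have $r\geq1$ and $\delta\geq2$. Apply Theorem \ref{thm:count} with $d=\delta-1$ and $\calS=\calA^{\cusp}(X)$, and use Corollary \ref{cor:number}.
\end{proof}

\section{Partially de Rham representations}\label{s:dR}

We now turn to the Galois side. We prove that $\calY$ is closed in Sect. \ref{ss:periods} and bound its tangent spaces in Sect. \ref{ss:tangent}. Truncated de Rham periods such as those in (dR2) were studied in families by Shah (\cite{Sha18}).

\subsection{Truncated periods in families}\label{ss:periods}

Let $\tau:F\hookrightarrow E$ induce the place $w$. Let $A$ be an affinoid $E$-algebra and $V$ a continuous representation of $\Gal_{F_w}$ on a finite free $A$-module. For large $m$, Sen--Fontaine theory attaches to $V$ a finite projective module $D_{\mathrm{dif}}^+(V)$ over $(A\otimes_{\Q_p}F_w(\zeta_{p^m}))[\![t]\!]$. Enlarge $E$, extend $\tau$ to $F_w(\zeta_{p^m})$, and let $D_\tau(V)$ be the corresponding direct factor. We use the following facts (see \cite[Sect. 3]{Fon04} over a field, and \cite{BeCo08, Bel15} in families).
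\begin{itemize}
\item The $A[\![t]\!]$-module $D_\tau(V)$ is projective of the same rank as $V$. It carries an $A$-linear operator $\nabla$ with $\nabla(tv)=tv+t\nabla(v)$. Its formation commutes with base change, tensor products and duals.
\item If $A=E$, the Hodge--Tate--Sen weights at $\tau$ are the eigenvalues of $-\nabla$ on $D_\tau(V)/t$.
\item If $A=E$, the space $(V\otimes_{\tau,F_w}t^aB_{\dR}^+/t^bB_{\dR}^+)^{\Gal_{F_w}}$ has the same dimension as the kernel of $\nabla$ on $t^aD_\tau(V)/t^bD_\tau(V)$. The analogous statement holds for $B_{\dR}$ and $D_\tau(V)[1/t]$.
\end{itemize}
For $A=E$, we say that $V$ is \emph{de Rham at $\tau$} if $D_\tau(V)[1/t]$ has a basis killed by $\nabla$. In that case $D_\tau(V)$ has a basis $e_i$ with $\nabla e_i=-k_ie_i$, where the $k_i$ are the Hodge--Tate weights at $\tau$. For a family $\rho$, we write
\[
W_\tau(\rho)=t^{-h}D_\tau(\End\rho)/t^{h+1}D_\tau(\End\rho).
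\]
This is a finite projective $A$-module. At a point, (dR2) says that $\dim\ker(\nabla\,|\,W_\tau(\rho))\geq m_\tau$.

\begin{Proposition}\label{prop:closed}
The set $\calY$ is a closed analytic subset of $\calX$, and it contains $\calA$.
\end{Proposition}
\begin{proof}
A point $x\in\calA_\mu$ with $\mu\in\calC$ clearly satisfies (dR1). Since $\rho_x$ is de Rham, the dimension in (dR2) is the number of pairs $(i,j)$ with $|k(\mu)_{\tau,i}-k(\mu)_{\tau,j}|\leq h$. This is at least $m_\tau$.

In a family of representations over an affinoid, both conditions are Zariski closed. Indeed, (dR2) is a rank condition on $\nabla$. Condition (dR1) says that the Sen polynomials lie in the image of $L$ under the finite morphism $(\mathbb{A}^n)^\Phi\rightarrow(\mathbb{A}^n)^\Phi/\mathfrak{S}_n^\Phi$, and this image is closed.

Let $\mathcal{U}$ be an affinoid open of $\calX$, with its reduced structure. By \cite[Lemma 7.8.11]{BC09}, there is a proper surjection $\mathcal{U}'\rightarrow\mathcal{U}$ over which the universal pseudocharacter comes from a representation on a vector bundle. The $\calC$-de Rham fibres form a closed analytic subset of $\mathcal{U}'$, and its image in $\mathcal{U}$ is closed by properness. Over an irreducible point $x$, every fibre is isomorphic to $\rho_x$. Hence $\calY\cap\mathcal{U}$ is the union of this image and the reducible locus. The latter is closed by \cite[Sect. 4]{Che14}.
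\end{proof}

\subsection{Tangent spaces}\label{ss:tangent}

\begin{Definition}
A weight $\mu\in\calC$ is \textbf{generic} if the following hold.
\begin{enumerate}
\item[(i)] We have $|k(\mu)_{\tau,i}-k(\mu)_{\tau,j}|>h$ whenever $i\not\sim_\tau j$.
\item[(ii)] If $\sigma\in\mathfrak{S}_n^\Phi$ and $k(\mu)\in\sigma L$, then $\sigma L=L$.
\end{enumerate}
\end{Definition}

\begin{Lemma}\label{lem:generic}
The points of $\calA$ of generic weight have density one.
\end{Lemma}
\begin{proof}
If $\mu$ is not generic, then $(a_1,\dots,a_r)$ lies in a fixed finite union of proper affine subspaces. So $\calC(X)$ contains $O(X^{r-1})$ such weights. Each carries $O(X^N)$ points, and we conclude by Corollary \ref{cor:number}.
\end{proof}

As in \cite{Che11, All16, HS22}, the vanishing of an adjoint Selmer group lets us bound a global tangent space by a local computation.

\begin{Proposition}\label{prop:tangent}
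If $x\in\calA$ is a good point of generic weight, then $\dim T_x\calY\leq\delta$.
\end{Proposition}
\begin{proof}
Let $\mu$ be the weight of $x$ and write $k=k(\mu)$. Enlarge $E$ so that $\rho_x$ is defined over $E$. Since $\rho_x$ is absolutely irreducible, there is an affinoid neighbourhood $\operatorname{Sp}A$ of $x$ in $\calY$ over which the universal pseudocharacter comes from a representation $\rho_A$ with irreducible fibres (\cite[Sect. 4]{Che14}). The ring $A$ is reduced, and every fibre of $\rho_A$ is $\calC$-de Rham.

For $\tau\in\Phi$, choose a basis $e_1,\dots,e_n$ of $D_\tau(\rho_x)$ with $\nabla e_i=-k_{\tau,i}e_i$. After shrinking $\operatorname{Sp}A$, it lifts to a basis of $D_\tau(\rho_A)$. Let $E_{ij}$ be the elementary matrix sending $e_j$ to $e_i$. On $D_\tau(\End\rho_x)=M_n(E[\![t]\!])$, the connection is given by
\begin{equation}\label{eq:bracket}
[\nabla,t^aE_{ij}]=(a-k_{\tau,i}+k_{\tau,j})\,t^aE_{ij}.
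\end{equation}
A tangent vector $A\rightarrow E[\epsilon]$, with $\epsilon^2=0$, gives a deformation $\rho_\epsilon$ of $\rho_x$. In the chosen basis, the connection on $D_\tau(\rho_\epsilon)$ is $\nabla+\epsilon B_\tau$, where $B_\tau\in M_n(E[\![t]\!])$ depends linearly on the tangent vector. Put $F_{ij}=t^{k_{\tau,i}-k_{\tau,j}}E_{ij}$. For $i\leq j$, let $b_{\tau,ij}$ be the coefficient of $F_{ij}$ in $B_\tau$.

\noindent\textbf{Step 1.} The linear map sending a tangent vector to $(b_{\tau,ij})_{\tau\in\Phi,\,i\leq j}$ is injective.

Suppose that all $b_{\tau,ij}$ vanish. By \eqref{eq:bracket}, we can write $B_\tau=[\nabla,C_\tau]$ with $C_\tau\in M_n(E[\![t]\!])$. The vectors $t^{k_{\tau,i}}(1-\epsilon C_\tau)e_i$ are then killed by $\nabla+\epsilon B_\tau$. So $\rho_\epsilon$ is de Rham at every $\tau\in\Phi$. Comparing traces and using the absolute irreducibility of $\rho_x$, we have $\rho_\epsilon^c\cong\rho_\epsilon^\vee\otimes\chi_{\cyc}^{1-n}$. Hence $\rho_\epsilon$ is also de Rham at every $\tau c$, and so it is de Rham at all places above $p$.

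The polarisation extends $\End(\rho_x)$ to a representation $\ad\rho_x$ of $\Gal_{F^+}$, and $T_x\calX$ is identified with $H^1(\Gal_{F^+,S},\ad\rho_x)$ (see \cite[Sect. 2]{NT23}). The Weil--Deligne representations of $\rho_x$ are pure, hence generic. Locally, therefore, $H^1_f=H^1$ away from $p$ and $H^1_f=H^1_g$ above $p$ (\cite[Sect. 1.2]{All16}). It follows that the class of $\rho_\epsilon$ lies in $H^1_f(F^+,\ad\rho_x)$. Now $\Pi_x$ is RACSDC and $\rho_x$ is irreducible over $F(\zeta_{p^\infty})$. Under exactly these hypotheses, the main theorem of \cite{Tho22} asserts that $H^1_f(F^+,\ad\rho_x)=0$.

\noindent\textbf{Step 2.} The vector $(b_{\tau,ii})_{\tau,i}$ lies in the span of $\nu_1,\dots,\nu_r$.

Since $A$ is reduced, the Sen polynomials define a morphism from $\operatorname{Sp}A$ to the reduced image of $L$ in $(\mathbb{A}^n)^\Phi/\mathfrak{S}_n^\Phi$. The quotient map is \'etale at $k$, because the $k_{\tau,i}$ are distinct for each $\tau$. Near $k$, the preimage of that image is thus the reduced scheme $\bigcup_\sigma\sigma L$. By genericity (ii), this coincides with $L$ near $k$. The weights of $\rho_\epsilon$ are the $k_{\tau,i}-\epsilon b_{\tau,ii}$, so they define a point of $L(E[\epsilon])$.

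\noindent\textbf{Step 3.} We have $b_{\tau,ij}=0$ whenever $i<j$ and $i\sim_\tau j$.

By (dR1), zero is an eigenvalue of $\nabla$ on every fibre of $W_\tau(\rho_A)$, with algebraic multiplicity at least $m_\tau$. By genericity (i), the multiplicity at $x$ is exactly $m_\tau$. As $A$ is reduced, the characteristic polynomial has the form $T^{m_\tau}H(T)$. After shrinking, $H(0)$ is a unit. The generalised kernel $W_0$ of $\nabla$ is then a direct summand of rank $m_\tau$, and its formation commutes with base change. By (dR2), $\nabla$ vanishes on every fibre of $W_0$. Hence it vanishes on $W_0$.

Consequently, each $E_{jj}\in\ker(\nabla\,|\,W_\tau(\rho_x))$ lifts to an element $E_{jj}+\epsilon C$ of $W_\tau(\rho_\epsilon)$ that is killed by the connection. This means that
\[
[B_\tau,E_{jj}]+[\nabla,C]=0\quad\text{ in }W_\tau(\rho_x).
\]
Let $i<j$ with $i\sim_\tau j$. Then $0<k_{\tau,i}-k_{\tau,j}\leq h$, so $F_{ij}$ is one of the monomial basis vectors of $W_\tau(\rho_x)$. Its coefficient in $[B_\tau,E_{jj}]$ is $b_{\tau,ij}$. Its coefficient in $[\nabla,C]$ is zero by \eqref{eq:bracket}. This proves the claim.

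By Steps 2 and 3, the image of the injective map in Step 1 has dimension at most $r+N$.
\end{proof}

\section{The Zariski closure}\label{s:closure}

We deduce the main theorem in Sect. \ref{ss:main}, and specialise it to forms of prescribed type in Sect. \ref{ss:types}.

\subsection{The main theorem}\label{ss:main}

\begin{Theorem}\label{thm:main}
There is a subset $\calA'\subset\calA$ of density one, consisting of good points, with the following properties.
\begin{enumerate}
\item[(i)] The Zariski closure $\calZ$ of $\calA'$ in $\calX$ is a non-empty finite union of irreducible components of $\calY$. Each has dimension $\delta$.
\item[(ii)] The space $\calY$ is smooth at every point of $\calA'$.
\item[(iii)] If the closure of a subset $\calS\subset\calA'$ contains no irreducible component of $\calZ$, then $\#\calS(X)\ll_\calS X^{\delta-1/\delta}\log X$. In particular, the closure of any subset of $\calA$ of positive upper density contains an irreducible component of $\calZ$.
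\end{enumerate}
\end{Theorem}
\begin{proof}
Let $\calA''$ be the set of good points of generic weight. It is contained in $\calA^{\cusp}$, and it has density one by Corollary \ref{cor:number} and Lemma \ref{lem:generic}. By Propositions \ref{prop:bounded} and \ref{prop:closed}, it lies in a quasi-compact open subset of $\calY$. So it meets only finitely many irreducible components $\calY_1,\dots,\calY_e$ of $\calY$. These have dimension at most $\delta$ by Proposition \ref{prop:tangent}.

Let $\calZ_i$ be the Zariski closure of $\calA''\cap\calY_i$. Either $\dim\calZ_i<\delta$, or $\calZ_i=\calY_i$ has dimension $\delta$. Let $\calZ_0$ be the union of the $\calZ_i$ of the first kind, and put
\[
\calA'=\calA''\smallsetminus\calZ_0 .
\]
By Corollaries \ref{cor:saving} and \ref{cor:number}, the set $\calA'$ has density one. In particular, it is non-empty. It lies in the union of the $\calY_i$ of the second kind. It is still dense in each of these, because they are irreducible of dimension $\delta>\dim\calZ_0$. This proves (i).

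A point $x\in\calA'$ lies on a component of dimension $\delta$ and satisfies $\dim T_x\calY\leq\delta$. This gives (ii). In the situation of (iii), the closure of $\calS$ has dimension less than $\delta$, so Corollary \ref{cor:saving} applies. For the last assertion, intersect the given subset with $\calA'$.
\end{proof}

\begin{Remark}
Take $\calZ$ as above, $d=\delta$ and $\calS=\calA^{\cusp}(X)$ in Theorem \ref{thm:count}. The two sides then have orders $X^{\delta+1}$ and $X^{\delta+1}\log X$. So that theorem is sharp up to the logarithm.
\end{Remark}

\subsection{Forms of prescribed type}\label{ss:types}

Let $\widetilde U$ be a compact open subgroup of $G(\A_{F^+}^\infty)$ that contains $U$ as a normal subgroup, agrees with $U$ outside $S$, and satisfies $\widetilde U\cap Z_G(F^+)=\{1\}$. Let $\sigma$ be an irreducible representation of $\widetilde U/U$. Denote by $\calA[\sigma]\subset\calA$ the set of eigensystems that occur in the $\sigma$-isotypic part of some $S_\mu$ with $\mu\in\calC$.

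\begin{Corollary}\label{cor:types}
The Zariski closure of $\calA[\sigma]$ contains an irreducible component of $\calY$ of dimension $\delta$.
\end{Corollary}
\begin{proof}
Apply Lemma \ref{lem:trace} to the idempotent attached to $\sigma$. It is supported on $\widetilde U$ and is positive at $1$. Hence the $\sigma$-isotypic part of $S_\mu$ has dimension $\gg\dim V_\mu$ when $\dim V_\mu$ is large. By Proposition \ref{prop:good} and Lemma \ref{lem:mult} (i), it contains $\gg\dim V_\mu$ distinct eigensystems. So $\calA[\sigma]$ has positive lower density, and Theorem \ref{thm:main} (iii) applies.
\end{proof}

\begin{Example}
Suppose that the places of $F^+$ above $p$ split in $F$. For each $v\mid p$, let $(\widetilde U_v,\sigma_v)$ be a Bushnell--Kutzko type for a supercuspidal representation (\cite{BK93}), and put $U_v=\ker\sigma_v$. Away from $p$, take $\widetilde U^p=U^p$ to be small at an auxiliary split place. Every eigenform of type $\sigma=\bigotimes_{v\mid p}\sigma_v$ is then supercuspidal above $p$, so it has infinite slope for every proper parabolic subgroup. Even along a single ray of weights, these forms are Zariski dense in a family of dimension $N+1$.
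\end{Example}

\end{document}
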